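\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}

\newcommand{\p}[1]{\par\medskip\noindent{\bfseries #1.}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\out}{\operatorname{Out}}
\newcommand{\fix}{\operatorname{Fix}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rb}{\overline{R}}
\newcommand{\cC}{\mathcal{C}}

\title[Conjugacy and isomorphism in abelian-by-nilpotent groups]{The conjugacy and isomorphism problems for abelian-by-nilpotent groups}
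\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the conjugacy problem and the isomorphism problem are undecidable for finitely presented abelian-by-nilpotent groups, even for linear ones. We also obtain a finitely presented metabelian group with undecidable twisted conjugacy and subgroup intersection problems.
\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{abelian-by-nilpotent} if it has an abelian normal subgroup with nilpotent quotient, and \emph{metabelian} if this quotient can be taken to be abelian. Finitely generated abelian-by-nilpotent groups have been studied since the 1950s, when Hall proved that they are residually finite \cite{Hall}. Their word problem is decidable, as it is for all finitely generated abelian-by-polycyclic groups (see \cite{BCM}), and Romanovskii solved their subgroup membership problem \cite{Romanovskii}.

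For Dehn's other two problems, algorithms are available only in smaller classes. The conjugacy problem is decidable in polycyclic groups \cite{Remeslennikov, Formanek} and, by a 1982 theorem of Noskov, in finitely generated metabelian groups \cite{Noskov}. Segal solved the isomorphism problem for polycyclic groups \cite{Segal}. To our knowledge, both parts of the following question have remained open, as have their analogues for abelian-by-polycyclic groups; see \cite{MillerSurvey} and \cite[Chapter 9]{LR} for surveys.

\begin{question}
\label{Qn:main}
Are the conjugacy problem and the isomorphism problem decidable for finitely presented abelian-by-nilpotent groups?
\end{question}

We answer both parts negatively. Write $\cC$ for the class of groups which are finitely presented, torsion-free and linear over $\mathbb{R}$, and which have an abelian normal subgroup whose quotient is nilpotent of class at most two.

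\begin{thmletter}
\label{thm:conjugacy}
There exist a group $\Gamma\in\cC$ and an element $t\in\Gamma$ such that no algorithm determines whether a given element of $\Gamma$ is conjugate to $t$.
\end{thmletter}

\begin{thmletter}
\label{thm:isomorphism}
No algorithm determines whether two groups in $\cC$, given by finite presentations, are isomorphic.
\end{thmletter}

By Noskov's theorem, class two is the smallest possible in Theorem \ref{thm:conjugacy}. The isomorphism problem for metabelian groups is not addressed here.

\p{Soluble versus linear groups}
Both problems were known to be undecidable for finitely presented soluble groups of derived length three \cite{Kharlampovich, BGS}, but in that class the word problem is undecidable too. Both were also known to be undecidable for finitely generated linear groups \cite{MillerBook}, and for finitely presented ones \cite{Bridson}, through examples which contain non-abelian free subgroups. Theorems \ref{thm:conjugacy} and \ref{thm:isomorphism} show that undecidability persists when solubility and linearity are imposed together.

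\p{Outer fixed points and twisted conjugacy}
Ciobanu and Logan compute fixed subgroups of endomorphisms of the free group of rank two \cite{CL}. An \emph{outer fixed point} of an endomorphism is a conjugacy class which is mapped into itself. They locate these classes using the abelianisation and the mapping torus, and then show that deciding whether such a class contains a fixed point amounts to a twisted conjugacy problem \cite[Lemma 7.1]{CL}. Here $u$ and $v$ are \emph{$\phi$-twisted-conjugate}, written $u\sim_\phi v$, if $u=\phi(x)vx^{-1}$ for some $x$.

A similar reduction holds in our metabelian groups. There the twisted conjugacy equation turns out to be a system of linear partial differential equations, and we are free to choose the system. For $\phi\in\aut(G)$ we write $M_\phi=G\rtimes\langle t\rangle$, with $txt^{-1}=\phi(x)$, for the mapping torus of $\phi$. For $b\in G$ we write $\iota_b$ for the inner automorphism $x\mapsto bxb^{-1}$.

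\begin{thmletter}
\label{thm:twisted}
There exist a finitely presented metabelian group $G$, an automorphism $\phi\in\aut(G)$ with $M_\phi\in\cC$, and an element $g\in\fix(\phi)$ such that neither of the following can be determined by an algorithm with input $b\in G$:
\begin{enumerate}[label=(\roman*)]
\item whether the outer fixed point $[g]$ of $\iota_b\circ\phi$ contains a fixed point of $\iota_b\circ\phi$;
\item whether $b\sim_\phi 1$.
\end{enumerate}
\end{thmletter}

The closest earlier results are positive. Ventura and Roman'kov solved the twisted conjugacy problem in finitely generated metabelian groups for endomorphisms which induce the identity modulo an abelian normal subgroup containing the derived subgroup \cite{VR}. It has been solved for all endomorphisms of polycyclic groups \cite{Romankov}, and Roy recently treated twisted conjugacy and outer fixed points in the soluble Baumslag--Solitar groups \cite{Roy}. The automorphism in Theorem \ref{thm:twisted} only just fails the hypothesis of Ventura and Roman'kov: the map $\sigma$ which it induces on the abelianisation satisfies $(\sigma-1)^2=0$.

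\p{Intersections of subgroups}
One can decide whether two finitely generated subgroups intersect trivially in free metabelian groups \cite{BMO} and in finitely generated abelian-by-cyclic groups \cite{Dong}. The latter paper leaves open the case of arbitrary finitely generated metabelian groups. Our construction settles this as well.

\begin{thmletter}
\label{thm:intersection}
There exist a finitely presented metabelian group $G$ and a finitely generated subgroup $B\leq G$ such that no algorithm determines whether a given finitely generated subgroup of $G$ intersects $B$ trivially.
\end{thmletter}

\p{Sources of the method}
We use three known ideas. The link between twisted conjugacy and conjugacy in mapping tori was exploited in \cite{BMMV}. Integer zeros of a polynomial $P$ correspond to monomials killed by the operator $P(y_0\partial_0,\ldots,y_m\partial_m)$, and this is the standard way to prove undecidability for partial differential equations; see Denef and Lipshitz \cite{DL}, and Abramov and Petkov\v{s}ek \cite{AP}. Finally, inverting $1+y$ alongside $y$ in order to obtain a finite presentation is due to Baumslag \cite{Baumslag}. The new step is to realise differential operators as automorphisms of metabelian groups.

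\p{Outline of the paper}
Section \ref{sec:tori} deduces Theorem \ref{thm:conjugacy} from Theorem \ref{thm:twisted}. In Section \ref{sec:prelim} we reduce both questions of Theorem \ref{thm:twisted} to a single additive equation, and state the two external results we need. In Section \ref{sec:construction} we attach an automorphism to each first-order differential operator and prove that its mapping torus lies in $\cC$. In Section \ref{sec:encoding} we choose the operators and prove Theorems \ref{thm:twisted} and \ref{thm:intersection}. Theorem \ref{thm:isomorphism} is proved in Section \ref{sec:iso}.

\section{Conjugacy in mapping tori}
\label{sec:tori}

Theorem \ref{thm:conjugacy} needs nothing beyond the statement of Theorem \ref{thm:twisted}, so we prove it first.

\begin{proof}[Proof of Theorem \ref{thm:conjugacy}]
Take $G$ and $\phi$ from Theorem \ref{thm:twisted}, and let $\Gamma:=M_\phi\in\cC$, with stable letter $t$. Every element of $\Gamma$ has the form $xt^j$ with $x\in G$ and $j\in\Z$, and
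\[
(xt^j)\,t\,(xt^j)^{-1}=xtx^{-1}=\bigl(\phi(x)x^{-1}\bigr)^{-1}t.
\]
Hence, for $b\in G$, the element $b^{-1}t$ is conjugate to $t$ if and only if $b\sim_\phi1$. By Theorem \ref{thm:twisted}, no algorithm determines whether this holds.
\end{proof}

\section{Preliminaries on twisted conjugacy}
\label{sec:prelim}

Let $A$ be an abelian group, written multiplicatively, and let $N$ be a $\Z A$-module. The metabelian group $G=N\rtimes A$ has multiplication $(n,a)(n',a')=(n+an',aa')$, and we regard $N$ and $A$ as subgroups of $G$. Suppose that $\sigma\in\aut(A)$, and that $T$ is an automorphism of the additive group $N$ satisfying
\begin{equation}
\label{eq:semilinear}
T(an)=\sigma(a)T(n)\qquad\text{for all }a\in A,\ n\in N.
\end{equation}
Then $\phi(n,a):=(Tn,\sigma(a))$ defines an automorphism of $G$. The next lemma is our counterpart of \cite[Lemma 7.1]{CL}.

\begin{lemma}
\label{lem:reduction}
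Suppose that $g\in A$ is fixed by $\sigma$ and acts on $N$ as multiplication by $2$. For $b\in N$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item\label{red:1} the conjugacy class $[g]$ contains a fixed point of $\iota_b\circ\phi$;
\item\label{red:2} $b\sim_\phi1$;
\item\label{red:3} $b=Tn-n$ for some $n\in N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x=(n,a)$, so that $x^{-1}=(-a^{-1}n,a^{-1})$. Then $xgx^{-1}=(n-gn,g)=(-n,g)$, and therefore $[g]=\{(n,g)\mid n\in N\}$. Moreover,
\[
\iota_b(\phi(n,g))=(b,1)(Tn,g)(-b,1)=(Tn-b,g).
\]
Thus \ref{red:1} and \ref{red:3} are equivalent. Next,
\[
\phi(x)x^{-1}=\bigl(Tn-\sigma(a)a^{-1}n,\ \sigma(a)a^{-1}\bigr).
\]
This element lies in $N$ precisely when $\sigma(a)=a$, and it then equals $Tn-n$. As we may take $a=1$, conditions \ref{red:2} and \ref{red:3} are equivalent.
\end{proof}

\p{Two external results}
Undecidability enters through the solution of Hilbert's tenth problem.

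\begin{theorem}[Davis, Putnam, Robinson and Matiyasevich, see \cite{Matiyasevich}]
\label{thm:DPRM}
There exist $m\geq1$ and a polynomial $P\in\Z[k_0,\ldots,k_m]$ such that the set
\[
S(P):=\{s\in\Z\mid P(s,k_1,\ldots,k_m)=0\text{ for some }k_1,\ldots,k_m\in\Z\}
\]
is not recursive.
\end{theorem}

For a homomorphism $\chi:A\to\mathbb{R}$, let $A_\chi$ denote the monoid $\{a\in A\mid\chi(a)\geq0\}$.

\begin{theorem}[Bieri and Strebel \cite{BS}]
\label{thm:BS}
Let $A$ be a finitely generated abelian group and let $N$ be a finitely generated $\Z A$-module. Suppose that, for every non-zero homomorphism $\chi:A\to\mathbb{R}$, the module $N$ is finitely generated over at least one of the monoid rings $\Z A_\chi$ and $\Z A_{-\chi}$. Then $N\rtimes A$ is finitely presented.
\end{theorem}

\section{From differential operators to automorphisms}
\label{sec:construction}

In this section we build the groups and automorphisms used in all four theorems. Fix $m\geq1$ and define the rings
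\[
R:=\Z\bigl[\tfrac12,\ y_i^{\pm1},\ (1+y_i)^{-1}\ \big|\ 0\leq i\leq m\bigr],
\qquad
\Rb:=\Z\bigl[\tfrac12,\ y_0^{\pm1},\ (1+y_0)^{-1}\bigr].
\]
Setting $y_1=\cdots=y_m=1$ gives a surjective ring homomorphism $\ev:R\to\Rb$, through which $\Rb$ is a cyclic $R$-module. Let $Y$ be the group of units of $R$ generated by $2$, the $y_i$ and the $1+y_i$. By unique factorisation, $Y$ is free abelian on these generators. Also, $Y$ spans $R$ additively. The maps $\theta_i:=y_i\,\partial/\partial y_i$ are commuting derivations of $R$, and each logarithmic derivative
\[
\lambda_i(r):=r^{-1}\theta_i(r)
\]
is a homomorphism from $Y$ to the additive group of $R$. Sums over $i$ always run from $0$ to $m$.

\subsection{The construction}

\begin{definition}
\label{def:operator}
Let $U=R^p$ and $W=R^q\oplus\Rb$, where $p\geq1$ and $q\geq0$. An additive map $L:U\to W$ is a \emph{first-order operator} with \emph{symbol} $E=(E_0,\ldots,E_m)$, where $E_i\in\Hom_R(U,W)$, if
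\begin{equation}
\label{eq:Leibniz}
L(fu)=fL(u)+\sum_i\theta_i(f)E_i(u)\qquad\text{for all }f\in R,\ u\in U.
\end{equation}
\end{definition}

Let $L$ be such an operator. Define a homomorphism
\[
\Delta:Y\to\Hom_R(U,W),\qquad\Delta(r):=\sum_i\lambda_i(r)E_i,
\]
and let $X:=\Delta(Y)$. The additive group of $W$ is torsion-free, so $A:=Y\times X$ is free abelian of finite rank. As the elements of $X$ are $R$-linear, the formula
\[
(r,\xi)\cdot(u,w):=(ru,\ rw+r\xi(u))
\]
defines an action of $A$ on $N:=U\oplus W$. We set $G_E:=N\rtimes A$. Note that this metabelian group depends on the symbol $E$ but not otherwise on $L$.

Now define automorphisms of the abelian groups $N$ and $A$ by
\[
T_L(u,w):=(u,\ w+L(u)),\qquad\sigma(r,\xi):=(r,\ \xi+\Delta(r)).
\]

\begin{lemma}
\label{lem:automorphism}
The map $\phi_L(n,a):=(T_L(n),\sigma(a))$ is an automorphism of $G_E$ which fixes $g:=(2,0)\in A$. For $b\in W\leq N$, each of the conditions in Lemma \ref{lem:reduction} is equivalent to $b\in L(U)$.
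\end{lemma}

\begin{proof}
For $r\in Y$, equation (\ref{eq:Leibniz}) reads $L(ru)=rL(u)+r\Delta(r)(u)$. Therefore
\begin{align*}
T_L\bigl((r,\xi)\cdot(u,w)\bigr)
&=\bigl(ru,\ r(w+L(u))+r(\xi+\Delta(r))(u)\bigr)\\
&=\sigma(r,\xi)\cdot T_L(u,w),
\end{align*}
which is (\ref{eq:semilinear}). The element $g$ acts on $N$ as multiplication by $2$, and it is fixed by $\sigma$ because $\Delta(2)=0$. So Lemma \ref{lem:reduction} applies, and the result follows from $T_L(u,w)-(u,w)=(0,L(u))$.
\end{proof}

We write $\Gamma_L$ for the mapping torus of $\phi_L$. Thus
\[
\Gamma_L=N\rtimes Q,\qquad\text{where }Q:=A\rtimes_\sigma\langle t\rangle
\]
and $t$ acts on $N$ as $T_L$. For $a=(r,\xi)\in A$ we have
\begin{equation}
\label{eq:commutator}
tat^{-1}a^{-1}=(1,\Delta(r)).
\end{equation}
Hence $[Q,Q]=X$, and this subgroup is central in $Q$. So $Q$ is nilpotent of class at most two. Both $N$ and $Q$ are torsion-free, and hence so is $\Gamma_L$.

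\subsection{Finite presentability}

\begin{lemma}
\label{lem:fp}
The groups $G_E$ and $\Gamma_L$ are finitely presented.
\end{lemma}

\begin{proof}
It suffices to consider $G_E$. Let $\pi:\Z A\to R$ be the surjective ring homomorphism with $\pi(r,\xi)=r$. The submodule $W$ of $N$ and the quotient $N/W\cong U$ are finitely generated $R$-modules on which $\Z A$ acts through $\pi$. Hence $N$ is finitely generated over every subring of $\Z A$ which $\pi$ maps onto $R$. By Theorem \ref{thm:BS}, it is enough to show, for each non-zero $\chi:A\to\mathbb{R}$, that $\pi(\Z A_\chi)$ or $\pi(\Z A_{-\chi})$ contains $Y$.

Suppose first that $\chi(1,\xi)\neq0$ for some $\xi\in X$. Then for each $r\in Y$ there is an integer $j$ with $(r,j\xi)\in A_\chi$, as required.

Otherwise, $\chi$ factors through a non-zero homomorphism $Y\to\mathbb{R}$, which we also call $\chi$. Each of the identities
\[
1+1=2,\qquad 1+y_i=(1+y_i)\quad(0\leq i\leq m)
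\]
is a linear relation between three elements of $Y$, and for at least one of them the three $\chi$-values are not all equal. Then either the smallest or the largest of these values occurs exactly once. After replacing $\chi$ with $-\chi$ if necessary, it is the smallest. Dividing by the corresponding term gives an identity $1=\pm r_1\pm r_2$ with $r_1,r_2\in Y$ and $\chi(r_1),\chi(r_2)>0$. For $r\in Y$ and $j$ sufficiently large, expanding $r=r(\pm r_1\pm r_2)^j$ expresses $r$ as an integer combination of elements of $Y$ on which $\chi$ is positive. Hence $Y\subseteq\pi(\Z A_\chi)$.
\end{proof}

\subsection{Linearity}

The map $T_L$ is not $R$-linear in general, but it becomes so once the first derivatives of $u$ are recorded as extra coordinates.

\begin{lemma}
\label{lem:linear}
The group $\Gamma_L$ is linear over $\mathbb{R}$.
\end{lemma}

\begin{proof}
Let the $\theta_i$ act coordinatewise on $U=R^p$. By (\ref{eq:Leibniz}), the map $C:=L-\sum_iE_i\theta_i$ is $R$-linear. On $\widetilde N:=U\oplus U^{m+1}\oplus W$, define $R$-linear automorphisms
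\begin{align*}
(r,\xi)\cdot\bigl(u,(v_i)_i,w\bigr)&:=r\,\bigl(u,\ (v_i+\lambda_i(r)u)_i,\ w+\xi(u)\bigr),\\
t\cdot\bigl(u,(v_i)_i,w\bigr)&:=\Bigl(u,\ (v_i)_i,\ w+C(u)+\sum_iE_i(v_i)\Bigr).
\end{align*}
The first formula gives an action of $A$, since the $\lambda_i$ are homomorphisms. Both $t\circ(r,\xi)$ and $\sigma(r,\xi)\circ t$ send $(u,(v_i)_i,w)$ to
\[
r\,\Bigl(u,\ (v_i+\lambda_i(r)u)_i,\ w+C(u)+\sum_iE_i(v_i)+(\xi+\Delta(r))(u)\Bigr),
\]
so we have an action of $Q$. The injective additive map $\kappa:N\to\widetilde N$ given by $\kappa(u,w):=(u,(\theta_iu)_i,w)$ is $Q$-equivariant, because $\theta_i(ru)=r(\theta_iu+\lambda_i(r)u)$ and $L=C+\sum_iE_i\theta_i$. Therefore $\Gamma_L=N\rtimes Q$ acts $R$-linearly on $V:=\widetilde N\oplus R$ by
\[
(n,z)\cdot(\tilde n,f):=(z\cdot\tilde n+f\kappa(n),\ f),
\]
and the subgroup $N$ acts faithfully. It follows that $\Gamma_L$ embeds in $\aut_R(V)\times Q$.

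The group $Q$ has the form $\Z^e\rtimes\Z$. Its affine action on $\Z^e$ and its projection to $\Z$ embed it in $\GL_{e+1}(\Z)\times\Z$, which is linear.

Finally, $V\cong R^\ell\oplus\Rb$ for some $\ell$. The summand $\Rb$ is the $R$-torsion submodule of $V$, so it is invariant under $\aut_R(V)$. So is $\mathfrak pV$, where $\mathfrak p:=\ker(\ev)$. These two submodules intersect trivially, and the quotients by them are $R^\ell$ and $\Rb^{\ell+1}$. Hence $\aut_R(V)$ embeds in $\GL_\ell(R)\times\GL_{\ell+1}(\Rb)$. Both $R$ and $\Rb$ embed in $\mathbb{R}$, by sending the $y_i$ to algebraically independent numbers.
\end{proof}

Combining these lemmas with the remarks after (\ref{eq:commutator}) gives the following.

\begin{proposition}
\label{prop:class}
For every first-order operator $L$, the group $\Gamma_L$ lies in $\cC$.
\end{proposition}

\section{From Diophantine equations to fixed points}
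\label{sec:encoding}

By Lemma \ref{lem:automorphism}, Theorem \ref{thm:twisted} requires a first-order operator for which membership in the image is undecidable. We first work with operators of higher order. For $P\in\Z[k_0,\ldots,k_m]$ write $P(\theta):=P(\theta_0,\ldots,\theta_m)$. For $s\in\Z$ write $P_s:=P(s,k_1,\ldots,k_m)$, regarded as an element of $\Z[k_0,\ldots,k_m]$ in which $k_0$ does not occur. Thus $s\in S(P)$ if and only if $P_s$ has a zero in $\Z^{m+1}$.

\begin{lemma}
\label{lem:PDE}
Let $P\in\Z[k_0,\ldots,k_m]$ and $s\in\Z$.
\begin{enumerate}[label=(\roman*)]
\item\label{PDE:1} If $P$ has no zero in $\Z^{m+1}$ then $P(\theta):R\to R$ is injective.
\item\label{PDE:2} There exists $f\in R$ with $P(\theta)f=0$ and $\ev(f)=y_0^s$ if and only if $s\in S(P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expanding each $(1+y_i)^{-1}$ as a power series embeds $R$ in the ring
\[
\mathbb{Q}[[y_0,\ldots,y_m]][y_0^{-1},\ldots,y_m^{-1}],
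\]
on which the $\theta_i$ act term by term. For $k\in\Z^{m+1}$, the operator $P(\theta)$ multiplies the coefficient of $y^k:=y_0^{k_0}\cdots y_m^{k_m}$ by $P(k)$. This proves \ref{PDE:1}.

For \ref{PDE:2}, if $P(k)=0$ with $k_0=s$ then $f=y^k$ has the required properties. Conversely, suppose that $P(\theta)f=0$ and $\ev(f)=y_0^s$. Let $R'$ be the subring of $R$ generated by $\frac12$ and the elements $y_i^{\pm1}$ and $(1+y_i)^{-1}$ with $i\geq1$. Expanding in $y_0$ alone embeds $R$ in the Laurent series ring $R'((y_0))$, and embeds $\Rb$ in $\Z[\frac12]((y_0))$. Write $f=\sum_jf_jy_0^j$ with $f_j\in R'$. Then
\[
\ev(f)=\sum_j\ev(f_j)\,y_0^j,\qquad P(\theta)f=\sum_j\bigl(P_j(\theta)f_j\bigr)\,y_0^j.
\]
Comparing coefficients of $y_0^s$ gives $\ev(f_s)=1$ and $P_s(\theta)f_s=0$. In particular $f_s\neq0$, so $P_s$ has an integer zero by \ref{PDE:1}.
\end{proof}

\p{Reduction to first order}
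We now introduce one unknown for each derivative of $f$. Fix $d\geq1$. Let $I$ be the set of multi-indices $\alpha\in\Z_{\geq0}^{m+1}$ with $|\alpha|:=\sum_i\alpha_i\leq d$, and let $J$ be the set of pairs $(\alpha,i)$ with $|\alpha|<d$ and $0\leq i\leq m$. Write $\mathbf 0$ for the zero multi-index and $\varepsilon_i$ for the $i$th unit vector. Take
\[
U:=R^I,\qquad W:=(R^J\oplus R)\oplus\Rb.
\]
For a polynomial $P=\sum_{\alpha\in I}p_\alpha k^\alpha$ of degree at most $d$, define $D_P:U\to R^J\oplus R$ by
\[
D_P(u):=\Bigl(\,(\theta_iu_\alpha-u_{\alpha+\varepsilon_i})_{(\alpha,i)\in J},\ \sum_{\alpha\in I}p_\alpha u_\alpha\Bigr).
\]
As the $\theta_i$ commute, induction on $|\alpha|$ shows that the first component vanishes if and only if $u_\alpha=\theta^\alpha u_{\mathbf 0}$ for all $\alpha\in I$. Hence
\begin{equation}
\label{eq:kernel}
\ker D_P=\bigl\{(\theta^\alpha f)_{\alpha\in I}\ \big|\ f\in R,\ P(\theta)f=0\bigr\}.
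\end{equation}
We use two maps $U\to W$:
\[
L_P(u):=\bigl(D_P(u),\ \ev(u_{\mathbf 0})\bigr),\qquad K_P(u):=\bigl(D_P(u),\ 0\bigr).
\]
Both are first-order operators with the same symbol $E$: the $(\alpha,i)$-coordinate of $E_i(u)$ is $u_\alpha$ for each $|\alpha|<d$, and all other coordinates of $E_i(u)$ are zero. This symbol does not depend on $P$, so all the maps $\phi_{L_P}$ and $\phi_{K_P}$ are automorphisms of one group $G:=G_E$.

For the rest of the paper, $m$ and $P$ are as in Theorem \ref{thm:DPRM} and $d$ is the degree of $P$. The polynomials $P_s$ then have degree at most $d$.

\begin{proof}[Proof of Theorem \ref{thm:twisted}]
Let $\phi:=\phi_{L_P}$ and $g:=(2,0)$. The group $G$ is finitely presented by Lemma \ref{lem:fp}, and $M_\phi\in\cC$ by Proposition \ref{prop:class}.

For $s\in\Z$ let $b_s:=(0,y_0^s)\in W$. This is the conjugate of $b_0$ by $(y_0,0)^s\in A$, so a word representing $b_s$ can be computed from $s$. By (\ref{eq:kernel}) and Lemma \ref{lem:PDE}\ref{PDE:2}, we have $b_s\in L_P(U)$ if and only if $s\in S(P)$. By Lemma \ref{lem:automorphism}, each of the two conditions in Theorem \ref{thm:twisted} therefore holds for $b=b_s$ if and only if $s\in S(P)$. This set is not recursive.
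\end{proof}

The remaining proofs vary the automorphism, so we record how automorphisms are given. Since $Y$ spans $R$, the group $G$ is generated by the standard generators of the $R$-modules $U$ and $W$ together with a basis of $A$. Each $\phi_L$ fixes $W$ pointwise, acts on $A$ as $\sigma$, and sends a standard generator $e$ of $U$ to $e+L(e)$. For $L=L_{P_s}$ or $L=K_{P_s}$, the coordinates of $L(e)$ are integers which can be read off from $P_s$. So the images of the generators can be computed from $s$.

\begin{proof}[Proof of Theorem \ref{thm:intersection}]
Let $B\leq G$ be generated by the standard basis of $U$ and the elements $(y_i,0)\in A$ for $0\leq i\leq m$. With $U_0:=\Z[y_0^{\pm1},\ldots,y_m^{\pm1}]^I$, we have
\[
B=\bigl\{\bigl((u,0),(y^k,0)\bigr)\ \big|\ u\in U_0,\ k\in\Z^{m+1}\bigr\}.
\]
Let $\psi_s:=\phi_{K_{P_s}}$. Generators of $\psi_s(B)$ can be computed from $s$, and
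\[
\psi_s\bigl((u,0),(y^k,0)\bigr)=\Bigl(\bigl(u,K_{P_s}(u)\bigr),\ \bigl(y^k,\textstyle\sum_ik_iE_i\bigr)\Bigr).
\]
The $E_i$ are linearly independent, so this element lies in $B$ if and only if $k=0$ and $D_{P_s}(u)=0$. Thus $B\cap\psi_s(B)=U_0\cap\ker D_{P_s}$.

If $s\notin S(P)$ then this group is trivial, by (\ref{eq:kernel}) and Lemma \ref{lem:PDE}\ref{PDE:1}. If $s\in S(P)$, say $P_s(k)=0$, then it contains the non-zero element $(\theta^\alpha y^k)_{\alpha\in I}$. The result follows, as $S(P)$ is not recursive.
\end{proof}

\section{Isomorphisms of mapping tori}
\label{sec:iso}

To prove Theorem \ref{thm:isomorphism} we need a way to produce isomorphisms between the groups $\Gamma_L$ and a way to rule them out. For the first, let $L:U\to W$ be a first-order operator with symbol $E$, and let $b\in W$. Define
\[
L^b:U\oplus R\to W\oplus R^{m+1},\qquad L^b(u,f):=\bigl(L(u)+fb,\ (\theta_if)_i\bigr).
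\]
After reordering the summands of the target, this is a first-order operator. Its symbol is given by $\widehat E_i(u,f)=(E_i(u),f\varepsilon_i)$, and does not depend on $b$.

\begin{lemma}
\label{lem:gauge}
If $b\in L(U)$ then $\phi_{L^b}$ and $\phi_{L^0}$ are conjugate in $\aut(G_{\widehat E})$. In particular, $\Gamma_{L^b}\cong\Gamma_{L^0}$.
\end{lemma}

\begin{proof}
Let $b=L(v)$. Define $R$-linear automorphisms of $U\oplus R$ and of $W\oplus R^{m+1}$ by
\[
F_1(u,f):=(u+fv,\ f),\qquad F_2\bigl(w,(f_i)_i\bigr):=\Bigl(w+\sum_if_iE_i(v),\ (f_i)_i\Bigr).
\]
Then $\widehat E_iF_1=F_2\widehat E_i$, as both sides send $(u,f)$ to $(E_i(u)+fE_i(v),f\varepsilon_i)$. Writing $G_{\widehat E}=\widehat N\rtimes\widehat A$, it follows that $F:=F_1\oplus F_2$ commutes with the action of $\widehat A$ on $\widehat N$. So $\Phi(n,a):=(F(n),a)$ is an automorphism of $G_{\widehat E}$. By (\ref{eq:Leibniz}),
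\[
L^0F_1(u,f)=\Bigl(L(u)+fb+\sum_i\theta_i(f)E_i(v),\ (\theta_if)_i\Bigr)=F_2L^b(u,f).
\]
Hence $FT_{L^b}=T_{L^0}F$, and so $\Phi\circ\phi_{L^b}=\phi_{L^0}\circ\Phi$.
\end{proof}

The kernel of a first-order operator is an additive subgroup, but need not be an $R$-submodule. We next show that the abstract group $\Gamma_L$ detects which of these occurs.

\begin{lemma}
\label{lem:invariant}
Let $L$ and $L'$ be first-order operators with $\Gamma_L\cong\Gamma_{L'}$. If $\ker L$ is an $R$-submodule then so is $\ker L'$.
\end{lemma}

\begin{proof}
We express the condition on $\ker L$ in terms of the group $\Gamma:=\Gamma_L=N\rtimes Q$ alone.

The element $g=(2,0)$ acts on $N$ as multiplication by $2$, so $[\Gamma,N]=N$. As $Q$ has class at most two, it follows that $N=[\Gamma,[\Gamma,\Gamma]]$. So $N$, the quotient $Q=\Gamma/N$ and the action of $Q$ on $N$ are determined by $\Gamma$.

Let $Z$ be the set of $z\in Q$ such that $z-1$ acts nilpotently on $N$. An element $z=(r,\xi)t^j$ acts as multiplication by $r$ on both $W$ and $N/W\cong R^p$. Since $R$ is a domain and $p\geq1$, we have $z\in Z$ if and only if $r=1$. Thus $Z=X\times\langle t\rangle$. Call $z\in Z$ \emph{distinguished} if $z$ and $[Q,Q]$ together generate $Z$. As $[Q,Q]=X$, the distinguished elements are those of $Xt\cup Xt^{-1}$. By (\ref{eq:commutator}), conjugating $t$ by $(r,0)$ gives $(1,-\Delta(r))t$. Since $X=\Delta(Y)$, every distinguished element is conjugate in $Q$ to $t$ or to $t^{-1}$.

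The subgroup of $N$ fixed by $t^{\pm1}$ is $\ker L\oplus W$. It is normal in $\Gamma$ if and only if $\ker L$ is invariant under multiplication by $Y$, that is, if and only if $\ker L$ is an $R$-submodule. Consequently, $\ker L$ is an $R$-submodule if and only if, for every distinguished $z$, the subgroup of $N$ fixed by $z$ is normal in $\Gamma$. This last property is preserved by isomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:isomorphism}]
Use the notation of Section \ref{sec:encoding}. Write $L_s:=L_{P_s}$ and $b:=b_0=(0,1)\in W$. We claim that
\[
\Gamma_{L_s^b}\cong\Gamma_{L_s^0}\quad\text{if and only if}\quad s\in S(P).
\]

Suppose that $s\in S(P)$. As $k_0$ does not occur in $P_s$, we have $0\in S(P_s)$. So $b\in L_s(U)$, by (\ref{eq:kernel}) and Lemma \ref{lem:PDE}\ref{PDE:2}, and the two groups are isomorphic by Lemma \ref{lem:gauge}.

Suppose that $s\notin S(P)$, and let $(u,f)\in\ker L_s^b$. Then
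\[
D_{P_s}(u)=0,\qquad\ev(u_{\mathbf 0})+\ev(f)=0,\qquad\theta_0f=\cdots=\theta_mf=0.
\]
The first equation gives $u=0$, by (\ref{eq:kernel}) and Lemma \ref{lem:PDE}\ref{PDE:1}. The third says that $f$ is a constant, and then the second gives $f=0$. So $\ker L_s^b$ is the zero submodule. On the other hand, $\ker L_s^0$ contains $(0,1)$ but not $(0,y_0)$, so it is not an $R$-submodule. By Lemma \ref{lem:invariant} the two groups are not isomorphic, and the claim is proved.

All of these groups lie in $\cC$, by Proposition \ref{prop:class}. They are mapping tori of automorphisms of the single finitely presented group $G_{\widehat E}$. The operators $L_s^b$ and $L_s^0$ send standard generators to integer vectors which can be read off from $P_s$, so, as in Section \ref{sec:encoding}, these automorphisms can be computed from $s$. Hence so can finite presentations of their mapping tori. An algorithm for the isomorphism problem in $\cC$ would therefore decide membership in $S(P)$, contradicting Theorem \ref{thm:DPRM}.
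\end{proof}

The same automorphisms give one further consequence.

\begin{corollary}
There exists a finitely presented metabelian group $H$ such that no algorithm determines whether two given automorphisms of $H$ are conjugate in $\aut(H)$. The same holds for conjugacy in $\out(H)$.
\end{corollary}

\begin{proof}
Let $H:=G_{\widehat E}$, and consider $\phi_{L_s^b}$ and $\phi_{L_s^0}$. If $s\in S(P)$ then they are conjugate in $\aut(H)$, by Lemma \ref{lem:gauge}. If $s\notin S(P)$ then their mapping tori are not isomorphic, so their images in $\out(H)$ are not conjugate.
\end{proof}

\end{document}
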